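\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bA}{\mathbf A}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Non-uniqueness for the Landau--Coulomb system]
{Non-uniqueness of Smooth Solutions of the Homogeneous Landau--Coulomb System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Cauchy problem for the spatially homogeneous Landau system of a two-species plasma with Coulomb interaction can have infinitely many solutions. For every $p<3/2$ we find masses, charges and compactly supported data in $L^p$ which give rise to a continuum of solutions. All of them are smooth for positive times, conserve mass, momentum and energy, and satisfy the entropy identity.
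\end{abstract}

\maketitle

\section{Introduction}

The spatially homogeneous Landau equation is well understood for hard potentials. Solutions exist and are smooth for positive times \cite{DV}, Gevrey regularity is propagated \cite{CLX}, and a moment of order larger than two is enough for uniqueness \cite{FH}. For the Coulomb potential, which is the case of plasma physics, Villani \cite{V} constructed global weak solutions, called H-solutions, for all data of finite mass, energy and entropy; see also \cite{D}. Guillen and Silvestre \cite{GS} proved that the Fisher information decreases. As a consequence, data with finite entropy and a few moments give rise to solutions which are smooth for $t>0$ \cite{DGGL,Ji}.

In the Coulomb case, uniqueness is known only under stronger assumptions. It holds in $L^1_tL^\infty_v$ \cite{F}, in weighted $L^p$ spaces with $p>3/2$ \cite{GGL} and $p=3/2$ \cite{GSun}, in a logarithmic modification of $H^{-1/2}$ \cite{HJL}, and when one of the two solutions is regular \cite{Ta}. Whether solutions with rougher data can branch at the initial time is a main open question of the theory (cf.\ \cite{GSun,Ta}). For several species, existence is studied in \cite{JWY} and uniqueness of bounded solutions in \cite{CL}. The purpose of this paper is to prove that branching does occur in a plasma with two species. To our knowledge, this is the first example of non-uniqueness for a homogeneous Landau--Coulomb model among solutions which obey the conservation laws and the H-theorem.

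Consider two species with masses $m_1=1$, $m_2=m$ and charges of absolute value $Z_1=1$, $Z_2=Z$. Their densities $F_i(t,v)\ge0$, $v\in\R^3$, solve
\begin{equation}\label{Landau}
\left\{
\begin{aligned}
&\partial_tF_i=\sum_{j=1}^2\frac{Z_i^2Z_j^2}{m_i}\,\nabla\cdot\int_{\R^3}a(v-w)
\Big[\frac{F_j(w)\nabla F_i(v)}{m_i}-\frac{F_i(v)\nabla F_j(w)}{m_j}\Big]dw,\\
&F_i(0,v)=F_i^0(v),\qquad i=1,2,
\end{aligned}\right.
\end{equation}
where $a(y)=|y|^{-1}\big(I-|y|^{-2}y\otimes y\big)$. Set
\[
A[h]=a*h,\qquad U[h]=\tr A[h]=2|\cdot|^{-1}*h,
\]
so that $\dv A[h]=\nabla U[h]$ and $\Delta U[h]=-8\pi h$. In terms of
\[
\eps=m/Z^2,\qquad \nu=Z^2/m^2,\qquad f=F_1/\eps,\qquad g=Z^2F_2,
\]
the equations \eqref{Landau} are the case $\eta=0$ of
\begin{equation}\label{sys}
\left\{
\begin{aligned}
\partial_tf&=\nabla\cdot\big(\bA\nabla f-\eps f\,\nabla U[f+\nu g]\big),\\
\partial_tg&=\nabla\cdot\big(\nu\bA\nabla g-g\,\nabla U[f+\nu g]\big),
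\end{aligned}\right.
\qquad \bA=A[g+\eps f]+\eta I .
\end{equation}
We call $f$ the light species and $g$ the heavy species. The viscosity $\eta$ is used only for approximation.

The masses $\int F_i$, the momentum $\sum_i m_i\int vF_i$ and the energy $\frac12\sum_i m_i\int|v|^2F_i$ are formally conserved. The entropy $H(F)=\sum_i\int F_i\log F_i$ formally satisfies
\begin{equation}\label{entropy}
H(F(t))+\int_0^tD(F(t'))\,dt'=H(F^0),
\end{equation}
where
\[
D(F)=\frac12\sum_{i,j}Z_i^2Z_j^2\iint F_i(v)F_j(w)\Big|a(v-w)^{1/2}
\Big(\frac{\nabla\log F_i(v)}{m_i}-\frac{\nabla\log F_j(w)}{m_j}\Big)\Big|^2dv\,dw .
\]
We write $\jap v=(1+|v|^2)^{1/2}$, $\mathcal S$ for the Schwartz space, $B_r(c)$ for the open ball with center $c$, $B_r=B_r(0)$, and $v=(v_1,v_\perp)\in\R\times\R^2$. Our main result is the following.

\begin{theorem}\label{main}
Let $1\le p<3/2$. There exist $\alpha\in(2,3/p)$ and $\nu_0>0$, and for each $\nu\in(0,\nu_0]$ a number $\eps_0>0$, with the following property. Suppose that $Z^2/m^2=\nu$ and $m/Z^2\le\eps_0$. Then there are $T>0$ and nonnegative, compactly supported data
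\[
F_1^0,F_2^0\in L^p(\R^3)\cap C^\infty(\R^3\setminus\{0\})
\]
of finite entropy for which \eqref{Landau} has a continuum of distinct solutions on $[0,T]$. For each of these solutions:
\begin{enumerate}
\item[(i)] $F_i\in C([0,T];L^1\cap L^p)\cap C^\infty((0,T];\mathcal S)$, and $F_i>0$ for $t>0$;
\item[(ii)] the masses, the momentum and the energy are constant, and \eqref{entropy} holds, on $[0,T]$;
\item[(iii)] $F_1(t,v)+F_2(t,v)\le Ce^{-|v|}(t+|v|^\alpha)^{-1}$.
\end{enumerate}
\end{theorem}

\begin{remark}
These solutions are H-solutions and are classical for $t>0$, and there is no external force. The exponent $p$ can be arbitrarily close to the value $3/2$ at which uniqueness is known for one species. By (iii) we have $\|F_i(t)\|_{L^\infty}\le C/t$, so the condition $L^1_tL^\infty_v$ of \cite{F} is missed only by a logarithm.
\end{remark}

\begin{remark}
The theorem requires $\sqrt m\ll Z\ll m$, that is, a heavy and highly charged second species. It does not decide uniqueness for a single species, which corresponds to $\eps=\nu=1$.
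\end{remark}

The mechanism is visible at $\eps=\nu=0$. In this limit the heavy particles do not diffuse, and they move with velocity $\nabla U[f]$. A heavy particle on the symmetry plane of two equal light clouds is unstable: a tiny push decides into which cloud it falls. Our data are even in $v_1$ and consist of infinitely many such stages, whose sizes and lifetimes decrease geometrically. Once the heavy particle of one stage has fallen, it changes the matrix $A[g]$ slightly. This shears the light clouds of the next larger stage, and so decides the fall there. The choice of a side is thus handed from stage to stage, and there is no first stage at which it is made.

The idea that unstable scale-invariant data lead to non-uniqueness comes from fluid mechanics \cite{JS,Vi,ABC}. Lacunary data in which each scale activates the next larger one were used for the Navier--Stokes equations in \cite{CP}. In our construction the heavy species becomes strongly concentrated, and we keep it smooth by a local version of the argument of \cite{GS}.

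Section \ref{sec2} contains two local estimates and the analysis of the limit $\eps=\nu=0$. Theorem \ref{main} is proved in Section \ref{sec3}.

\section{Some Lemmas}\label{sec2}

We begin with Moser's estimate for a diffusion matrix which need not be bounded (cf.\ \cite{Tr}). The polynomial dependence on $K$ will be needed.

\begin{lemma}\label{moser}
Let $K\ge2$ and $0\le t_1-t_0\le1$. Let $u\ge0$ be a smooth solution of $\partial_tu=\nabla\cdot(\bA\nabla u-u\beta)$ in $[t_0,t_1]\times \overline{B_{1/2}}$, with $\bA$ symmetric. Assume that at each time
\[
\bA\ge K^{-1}I,\qquad \|\bA\|_{L^2(B_{1/2})}+\|\beta\|_{L^4(B_{1/2})}+\|u\|_{L^1(B_{1/2})}\le K .
\]
If $t_1-t_0\ge1/K$, or if $u(t_0)\le K$, then $u(t_1,0)\le K^{C}$ with an absolute constant $C$.
\end{lemma}

\begin{proof}
Let $w=\max(u/K,1)$. In the second case extend $w$ by $1$ for $t<t_0$. Put $Q_r=(t_1-r/K,t_1]\times B_r$, and let $\frac14\le r<r'\le\frac12$ and $n\ge1$. We multiply the equation by $\chi^2(w^{2n-1}-1)$, where $\chi$ is a cutoff function between $Q_r$ and $Q_{r'}$. After Cauchy's inequality, the error terms are multiples of $\iint(1+|\bA|+|\beta|^2)w^{2n}$. By H\"older's inequality in $v$, the function $z=w^n$ therefore satisfies
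\[
\|z\|^2_{L^\infty_tL^2_v(Q_r)}+\|\nabla z\|^2_{L^2(Q_r)}\le\Big(\frac{nK}{r'-r}\Big)^{C}\|z\|^2_{L^2_tL^4_v(Q_{r'})}.
\]
The left side controls the square of the norm of $z$ in $L^{7/3}_tL^{14/3}_v(Q_r)$. Iterating with $n=(7/6)^i$ and using the $L^1$ bound, we obtain
\[
\sup_{Q_r}w\le\Big(\frac K{r'-r}\Big)^C\|w\|_{L^2_tL^4_v(Q_{r'})}\le\Big(\frac K{r'-r}\Big)^{C'}\Big(\sup_{Q_{r'}}w\Big)^{3/4}.
\]
An iteration over the radii completes the proof.
\end{proof}

The next lemma controls the heavy species without any smallness assumption on its density. The lifting to $\R^6$ in its proof is due to Guillen and Silvestre. We also use their inequality \cite{GS}: if $F>0$ is smooth and even on $\mathbb S^2$, and $L_k=(e_k\times\sigma)\cdot\nabla_\sigma$, then
\begin{equation}\label{sphere}
\sum_{k,l=1}^3\int_{\mathbb S^2}F\,(L_lL_k\log F)^2\,d\sigma\ge\frac{19}4\sum_{k=1}^3\int_{\mathbb S^2}F\,(L_k\log F)^2\,d\sigma .
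\end{equation}

\begin{lemma}\label{heavy}
Let $K\ge2$, $\eps,\nu,\eta\in(0,1]$ and $0<t_1-t_0\le1$. Let $f,g\in C^1([t_0,t_1];\mathcal S)$ be nonnegative and satisfy the second equation of \eqref{sys}, with $g>0$ for $t>t_0$. Assume that at each time
\[
\int(f+g)\jap w^{-1}dw\le K,\qquad f\le K\ \text{ in }B_2,\qquad
\int_{|w|\ge1}a(v-w)g(w)\,dw\ge K^{-1}I\ \text{ for }v\in B_1 .
\]
If $t_1-t_0\ge1/K$, or if $\|g(t_0)\|_{C^2(B_2)}\le\nu^{-5/3}$, then
\[
g(t_1,0)\le C(K,\nu),\qquad \nu\,U[g](t_1,0)\le\varpi_K(\nu),
\]
where $\varpi_K(\nu)$ depends only on $K$ and $\nu$, and tends to $0$ as $\nu\to0$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $K$. Put
\[
\zeta=(1-|v|^2)_+,\quad\chi=\zeta^{24},\quad\xi=\nabla\log g,\quad
\Xi=|\nabla\xi|+|\xi|^2+\zeta^{-2},\quad J=\int\chi g|\xi|^2 .
\]
The identity $\int\chi g|\xi|^4=-\int g\dv(\chi|\xi|^2\xi)$ and Young's inequality give
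\begin{equation}\label{quartic}
cJ^2\le\int\chi g\,\Xi^2\le C\int\chi g|\nabla\xi|^2+C .
\end{equation}
The derivative of $J$ in a direction $h$ is $J'[h]=\int\chi(2\xi\cdot\nabla h-|\xi|^2h)$. For a symmetric matrix field $B$ and a vector field $\beta$, integration by parts gives
\begin{equation}\label{var}
\begin{gathered}
|J'[h]|\le C\int\chi\,\Xi\,|h|,\qquad
|J'[\beta\cdot\nabla g]|\le C\|\beta\|_{C^1(B_1)}\int\chi\zeta^{-1}g|\xi|^2,\\
J'[B:D^2g]\le-2\int\chi g\tr(\nabla\xi\,B\,\nabla\xi)+C\int\chi g\big(|\nabla B|+\zeta^{-1}|B|\big)\Xi^{3/2}.
\end{gathered}
\end{equation}

Write $y=v-w$, $r=|y|$ and $z=(v+w)/2$. Fix a smooth function $0\le\vartheta\le1$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For small $\delta>0$ let $\kappa=\vartheta^2\big(r/(\delta\zeta(z)^2)\big)$, with $\kappa=0$ where $\zeta(z)=0$. On the set $\{\kappa\ne0\}$ the numbers $\zeta(v),\zeta(w),\zeta(z)$ are comparable, and we do not distinguish them in estimates. The equation for $g$ reads
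\begin{equation}\label{split}
\partial_tg=\nu Q_1+\nu Q_2+\nu(\eps A[f]+\eta I):D^2g-(1-\nu\eps)\nabla U[f]\cdot\nabla g+8\pi fg,
\end{equation}
where $Q_1$ and $Q_2$ are the Landau operators of $g$ with kernels $\kappa a$ and $(1-\kappa)a$.

\smallskip
{\bf Step 1. Estimate of $J'[Q_1]$.}
Let $F=g(v)g(w)$, $\omega=\kappa r^{-3}$ and $\Omega_k=(e_k\times y)\cdot(\nabla_v-\nabla_w)$. In this step gradients are taken in $\R^6$. The fields $\Omega_k$ annihilate $z$ and $r$, and $\nabla\Omega_k=\Omega_k\nabla+\mathsf R_k\nabla$ with constant antisymmetric matrices $\mathsf R_k$. We have $Q_1=\int\mathcal LF\,dw$, where $\mathcal LF=\sum_k\Omega_k(\omega\Omega_kF)$. Put
\[
G=\operatorname{diag}(\chi(v)I,\chi(w)I),\quad \mathbf p=\nabla\log F,\quad W_k=\Omega_k\log F,\quad
\dot G_k=\Omega_kG+\mathsf R_kG-G\mathsf R_k .
\]
The first variation of $\iint F\,G\mathbf p\cdot\mathbf p$ at $F=g\otimes g$ is the sum of the first variations of $J$ at $v$ and at $w$. Hence
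\begin{align}
2J'[Q_1]&=\iint\big(2G\mathbf p\cdot\nabla\mathcal LF-(G\mathbf p\cdot\mathbf p)\,\mathcal LF\big)\notag\\
&=-\sum_k\iint F\Big(2G\nabla W_k\cdot\nabla(\omega W_k)+2\dot G_k\mathbf p\cdot\nabla(\omega W_k)+\omega W_k\,\dot G_k\mathbf p\cdot\mathbf p\Big).\label{lift}
\end{align}
For the second line, integrate the outer $\Omega_k$ by parts and use $\Omega_k\mathbf p=\nabla W_k-\mathsf R_k\mathbf p$. All terms are integrable at $y=0$ because $W=O(r^2)$. On $\{\kappa\neq0\}$ we have
\begin{equation}\label{G}
|G-\chi(z)I|+|\dot G_k|\le C\chi r/\zeta\le C\delta\chi .
\end{equation}

Split $\nabla=\nabla^t+\nabla^n$ into its components tangent and normal to the spheres on which $z$ and $r$ are constant. Since $\nabla^t\omega=0$,
\[
2\sum_k\nabla W_k\cdot\nabla(\omega W_k)\ge2\omega|\nabla^tW|^2+\omega|\nabla^nW|^2-\frac{|\nabla\omega|^2}\omega|W|^2 .
\]
Since $|\nabla r|^2=2$, we have
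\[
\frac{|\nabla\omega|^2}\omega\le\frac{37}2\,\frac\omega{r^2}+Cr^{-5}\mathbf 1_{\mathcal T},\qquad
\mathcal T=\{\delta\zeta(z)^2/2\le r\le\delta\zeta(z)^2\}.
\]
On each sphere $F$ is even in $\sigma=y/r$, $\Omega_k=2L_k$ and $|\nabla^tW|^2=2r^{-2}|\nabla_\sigma W|^2$. So \eqref{sphere} gives $2\int F|\nabla^tW|^2d\sigma\ge19r^{-2}\int F|W|^2d\sigma$. As $19>37/2$, the first term of \eqref{lift}, with $G$ replaced by $\chi(z)I$, is at most
\[
-c\iint\chi F\omega\big(|\nabla W|^2+r^{-2}|W|^2\big)+C\iint_{\mathcal T}\chi Fr^{-5}|W|^2 .
\]
We estimate the remaining terms by \eqref{G} and Cauchy's inequality, and we use $|W|\le Cr|\mathbf p|$ on $\mathcal T$. For small $\delta$ this yields
\[
J'[Q_1]\le\iint_{r\le\delta\zeta(z)^2}\chi F\Big(C\zeta^{-2}r^{-1}|\mathbf p|^2+C\zeta^{-2}r|\mathbf p|^4+C_\delta\zeta^{-6}|\mathbf p|^2\Big).
\]
Here $\zeta^{-2}r\le C\delta$ and $\zeta^{-2}r^{-1}|\mathbf p|^2\le\delta|\mathbf p|^4+\delta^{-1}\zeta^{-4}r^{-2}$. For fixed $w$, Hardy's inequality gives $\int\chi\zeta^{-4}g\,r^{-2}dv\le4\int|\nabla_v(\zeta^{10}\sqrt g)|^2dv$. We conclude that
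\begin{equation}\label{near}
J'[Q_1]\le C\delta\int\chi g\,\Xi^2+C_\delta\int\chi g\,\zeta^{-6}\Xi^{3/2}.
\end{equation}

\smallskip
{\bf Step 2. Estimate of the other terms.}
If $v\in B_1$ and $\kappa\ne1$, then $r\ge\delta\zeta(v)^2/8$. Hence the derivatives of order $i\le2$ of $(1-\kappa)a$ are bounded by $C_\delta\zeta(v)^{-2-2i}\jap w^{-1}$. Integrating by parts in $w$, we find that $Q_2=B:D^2g+\beta\cdot\nabla g+bg$ in $B_1$, with
\[
B\ge K^{-1}I,\qquad\zeta^{-1}|B|+|\nabla B|+|\beta|+|b|\le C_\delta\zeta^{-6}.
\]
The matrix $\eps A[f]+\eta I$ is nonnegative and bounded in $C^1(B_1)$. The field $\nabla U[f]$ is bounded in $C^{1/2}(B_{3/2})$. For any $\gamma>0$ it is therefore, in $B_1$, the sum of a field bounded by $\gamma$ and a field with $C^1$ norm at most $C_\gamma$.

We insert these facts and \eqref{near} into \eqref{split}, use \eqref{quartic} and \eqref{var}, and fix $\delta$ small in terms of $K$. This gives
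\[
\frac{dJ}{dt}\le C\nu+\int\chi g\Big(-c\nu\,\Xi^2+C(\nu\zeta^{-6}+\gamma)\Xi^{3/2}+C_\gamma\zeta^{-1}\Xi\Big)
\le-c\nu J^2+\frac{C\gamma^4}{\nu^3}+\frac{C_\gamma}\nu .
\]

\smallskip
{\bf Step 3. Conclusion.}
It follows that
\[
J(t)\le\min\Big(\limsup_{t'\downarrow t_0}J(t'),\frac C{\nu(t-t_0)}\Big)+\frac{C\gamma^2}{\nu^2}+\frac{C_\gamma}\nu .
\]
Since $g\ge0$, we have $|\nabla g|^2\le Cg\|g\|_{C^2(B_2)}$ in $B_1$. So in the second case of the lemma the upper limit is at most $C\nu^{-5/3}$. As $\gamma$ is arbitrary, in both cases $\nu^2J(t_1)\to0$ uniformly as $\nu\to0$.

Sobolev's inequality gives $\|g\|_{L^3(B_{3/4})}\le C(1+J)$. Together with the mass bound this implies $U[g](t_1,0)\le C(1+J(t_1))^{1/2}$, which proves the second assertion. The $L^3$ bound also controls $\bA$ in $L^2(B_{1/2})$ and $\nabla U[f+\nu g]$ in $L^4(B_{1/2})$. It holds on the second half of $[t_0,t_1]$ in the first case, and on the whole interval in the second. Lemma \ref{moser} now gives the first assertion.
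\end{proof}

We next describe the stages. Let $\bar n\ge1$ be an integer, which will be fixed in Section \ref{sec3}, and let $\theta>0$ be small in terms of $\bar n$. Put
\[
M=\theta^3,\quad R=\theta^{-\bar n},\quad L=R^3\theta^{-12},\quad k_0=\bar n+3,\quad
q=1+\frac1{\theta L},\quad T_*=\log(\theta^{-6}L^2).
\]
For $j\in\mathbb Z$, the length, time and mass of stage $j$ are
\[
\ell_j=\theta^j,\qquad\tau_j=(\theta^2/q)^j=\ell_j^\alpha,\qquad\mu_j=\ell_j^3/\tau_j=(q\theta)^j .
\]
This defines $\alpha=2+\log q/\log(1/\theta)$, which tends to $2$ as $\theta\to0$. Let $O_j$ be the identity for even $j$ and the exchange of $v_2$ and $v_3$ for odd $j$. Fix a radial function $0\le\psi\in C_c^\infty(B_{1/8})$ with $\int\psi=1$, and set
\begin{gather*}
\Psi=\tfrac12\big(\psi(\cdot-e_1)+\psi(\cdot+e_1)\big),\qquad c_j=L\ell_jO_je_2,\qquad x_j=(L-\tfrac12)\ell_jO_je_2,\\
f_j^0(v)=\frac1{\tau_j}\Psi\Big(\frac{v-c_j}{\ell_j}\Big),\qquad
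\rho(t,v)=\max\Big(t,\Big(\frac{|v|}{2L}\Big)^\alpha\Big).
\end{gather*}
Stage $j$ consists of the light density $f_j^0$ and a heavy mass $M\mu_j$ at $x_j$.

To pass to \emph{frame $j$} means to replace each density $h$ by $\tau_jh(\tau_jt,\ell_jO_jv)$. This preserves \eqref{sys}, with $\eta$ replaced by $q^{-j}\eta$, and it turns stage $j+k$ into stage $k$. Note that $\rho(\tau_jt,\ell_jO_jv)=\tau_j\rho(t,v)$.

Let $V=U[\Psi]$. By Newton's theorem, $V(y)=|y-e_1|^{-1}+|y+e_1|^{-1}$ outside the support of $\Psi$. On the plane $y_1=0$ we thus have
\begin{equation}\label{V}
\partial_1^2V=\frac{2(2-|y|^2)}{(1+|y|^2)^{5/2}},\qquad
\partial_2\partial_1^2V=-\frac{6(4-|y|^2)}{(1+|y|^2)^{7/2}}\,y_2 .
\end{equation}
Fix an absolute constant $d\in(0,\frac14]$ such that, for $|y_1|\le d$,
\begin{equation}\label{d}
\partial_1^2V\ge\tfrac14\ \text{ if }|y_\perp|\le1,\qquad
\tfrac32\le\partial_1^2V\le\tfrac92\ \text{ if }|y_\perp|\le\tfrac12+d .
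\end{equation}
Fix also $\Phi\in C_c^\infty(B_4)$, odd in $y_1$, radial in $y_\perp$ and equal to $y_1$ in $B_3$. Put $\Phi_j(v)=\Phi((v-c_j)/\ell_j)$.

When $\eps=\nu=\eta=0$, the light species solves the linear equation
\begin{equation}\label{weak}
\frac d{dt}\int h\varphi=\int h\big(A[g]:D^2\varphi+\nabla U[g]\cdot\nabla\varphi\big),\qquad\varphi\in C_c^\infty(\R^3).
\end{equation}
Let $0\le T'\le T_*$, $N\in\{0,1,\dots,\infty\}$ and $s\in[-1,1]$. A \emph{limit configuration} on $[0,T']$ consists of a function $f$, and of functions $f_k$ and curves $X_k$ indexed by all integers $k\le N$, with the following properties.
\begin{enumerate}
\item[(L1)] $f$ and the $f_k$ are nonnegative, weakly continuous solutions of \eqref{weak}, where $g=\sum_kg_k$ and $g_k(t)=M\mu_k\delta_{X_k(t)}$. Moreover
\[
f_k(0)=f_k^0,\quad f(0)=\sum_kf_k^0,\quad\sum_kf_k\le f,\quad\int f_k\le\mu_k,\quad f_k\le\sup f_k^0 .
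\]
\item[(L2)] $\dot X_k=\nabla U[f](t,X_k)$ and $X_k(0)=x_k$, except that $X_N(0)=x_N+s\ell_Ne_1$ if $N<\infty$.
\item[(L3)] $\rho f\le R$ and $|\nabla U[f]|\le\theta^2R\,t^{1/\alpha-1}$.
\end{enumerate}
Seen in a frame $k<0$, a limit configuration is again one, on an interval of length at most $\theta^{2|k|}T_*$. The heart of the paper is the next lemma. It says that the choice of a side passes from stage $1$ to stage $0$.

\begin{lemma}\label{crucial}
If $\theta$ is small enough, every limit configuration has the following properties.
\begin{enumerate}
\item[(i)] For $t\le T'$, the mass of $f+g$ in $\overline{B_{2L}}$ is at most $5/4$, and $|X_0-c_0|\le3$.
\item[(ii)] Let $T'=T_*$. Assume either that $N=0$ and $s=1$, or that $N\ge1$ and $\int\Phi_1\,g(\tau_1T_*)\ge dM\mu_1$. Then $\int\Phi_0\,g(T_*)>dM$.
\end{enumerate}
\end{lemma}

Its proof rests on three further lemmas. In the rest of this section constants do not depend on $\theta$. We write $O(\theta^\infty)$ for a quantity which is $O(\theta^n)$ for every $n$. The exponent $c>0$ in $O(\theta^c)$ may decrease from line to line, so that powers of $T_*=O(\log(1/\theta))$ are absorbed. The push exerted by stage $1$ on stage $0$ will have the size
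\[
P=M\mu_1\ell_1/L^2=q\theta^5/L^2 .
\]

\begin{lemma}\label{leak}
Let $h\ge0$ solve \eqref{weak} on $[0,t]$, and let $\mathcal G=\{r<|v-x|<2r\}$. Assume that $h(0)=0$ in $\mathcal G$, and that on $[0,t]$ we have $\int_{\mathcal G}h\le\mu$ and $U[g]+r|\nabla U[g]|\le b$ in $\mathcal G$. Then for every $n\ge1$,
\[
\int_{B_r(x)}h(t)-C_n\mu\Big(\frac{bt}{r^2}\Big)^n\le\int_{B_r(x)}h(0)\le\int_{B_{2r}(x)}h(t)+C_n\mu\Big(\frac{bt}{r^2}\Big)^n .
\]
\end{lemma}

\begin{proof}
Choose a cutoff function $\chi_n$ between $B_r(x)$ and $B_{2r}(x)$ whose gradient has compact support in $\mathcal G$. Choose cutoff functions $\chi_1,\dots,\chi_{n-1}\in C_c^\infty(\mathcal G)$, all at scale $r$, such that $\chi_{i-1}=1$ on the support of $\nabla\chi_i$. Let $\chi_0=\mathbf 1_{\mathcal G}$. Then $|\frac d{dt}\int h\chi_i|\le C_nbr^{-2}\int h\chi_{i-1}$. It remains to integrate these $n$ inequalities one after the other.
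\end{proof}

\begin{lemma}[isolation of the stages]\label{isol}
In a limit configuration we have $f=\sum_kf_k$ and $|X_k-c_k|\le R\max(1,\ell_k)$. The mass of $\sum_{k<0}f_k$ in $\overline{B_{2L}}$ is $O(\theta^\infty)$. Moreover,
\begin{gather}
|\nabla U[f-f_k]|+|\nabla U[g-g_k]|\le\frac{\theta^8}R,\quad U[g-g_k]\le CM\theta\quad\text{in }B_{6R}(c_k),\ \ 0\le k\le k_0,\label{other}\\
|\partial_1U[f-f_0]|\le\theta P\quad\text{in }B_3(c_0),\label{direct}\\
|X_k-c_k|^2\le C\theta T_*\quad\text{for }2\le k\le k_0 .\label{deep}
\end{gather}
\end{lemma}

\begin{proof}
By (L3) each $X_k$ moves by at most $R/2$, which gives the bound on $|X_k-c_k|$. In $B_{5L}$, the stages $k<0$ then contribute at most $CML^{-1}\sum_{k<0}q^k=CM\theta$ to $U[g]$, and at most $CM/L^2$ to $|\nabla U[g]|$. The stages $k\ge0$ carry a heavy mass of at most $2M$. Hence Lemma \ref{leak} applies with $b=CM$ whenever $\mathcal G\subset B_{5L}$, $r\ge1/8$, and all $X_k$ stay at distance at least $r/4$ from $\mathcal G$.

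First let $h=f-\sum_kf_k$, which is a nonnegative solution with $h(0)=0$. We apply Lemma \ref{leak} in frame $k<0$, with $x=0$, $r=2L$ and $n=1$. By (L3) we can take $\mu=CRL^3$. So the mass of $h$ in $B_{2L\ell_k}$ is at most $C(\theta)\mu_k\theta^{2|k|}$. Letting $k\to-\infty$ gives $h=0$.

Next set $\mathcal B_k=B_{4R\max(1,\ell_k)}(c_k)$ for $k\le k_0$, and $\mathcal B_k=B_{|c_{k_0}|/2}(0)$ for $k>k_0$. We apply Lemma \ref{leak} with $B_{2r}(x)=\mathcal B_k$. For $f_k$ with $0\le k\le k_0$, and for $\sum_{k>k_0}f_k$, we do this in frame $0$. For $f_k$ with $k<0$ we do it in frame $k$, which bounds the mass outside $\mathcal B_k$ by $C_n\mu_k(\theta^{2|k|}MT_*)^n$. Altogether,
\[
\sum_k\int_{\R^3\setminus\mathcal B_k}f_k=O(\theta^\infty).
\]
This gives the assertion on $\sum_{k<0}f_k$. For $0\le k\le k_0$, (L3) gives $f\le\theta^{-C}$ in $B_{7R}(c_k)$. So the escaped mass contributes only $O(\theta^\infty)$ to $\nabla U$ in $B_{6R}(c_k)$. The ball $B_{6R}(c_k)$ is at distance at least $L\theta^{k_0}/4=R^2\theta^{-9}/4$ from $\mathcal B_i$ and $X_i$ when $i\ne k$, and at distance at least $L\ell_i/2$ when $i<0$. This proves \eqref{other}. Since $|\partial_1|y|^{-1}|=|y_1||y|^{-3}$ and all centers lie in the plane $v_1=0$, we also find in $B_3(c_0)$ that
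\[
|\partial_1U[f-f_0]|\le CRL^{-3}+C\mu_{k_0+1}\theta^{k_0}L^{-2}+O(\theta^\infty)\le\theta P .
\]

Finally let $2\le k\le k_0$. Let $\varphi$ be $|v-c_k|^2$ times a cutoff function between $B_{5R}(c_k)$ and $B_{6R}(c_k)$, and put $E=\int f_k\varphi+M\mu_k|X_k-c_k|^2$. The interaction between $X_k$ and the part of $f_k$ in $\mathcal B_k$ does not change $E$, because
\[
2\tr a(y)+2y\cdot\nabla(2|y|^{-1})=0 .
\]
By \eqref{other}, all other interactions give $\dot E\le C\mu_kM\theta$. Since $E(0)\le C\mu_k\theta^{2k}$, we obtain $|X_k-c_k|^2\le C(\theta^{2k-3}+\theta T_*)$, and \eqref{deep} follows.
\end{proof}

Let $Y_k(t)=\ell_k^{-1}O_k(X_k(\tau_kt)-c_k)$ be the relative position of the heavy particle of stage $k$ in its own frame. Its first component is denoted by $Y_{k,1}$.

\begin{lemma}\label{trap}
Let $k\le\min(1,N)$ and $0\le t\le T'/\tau_k$. In frame $k$, the light density $\tilde f$ of stage $k$ satisfies
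\begin{equation}\label{frozen}
\Big|\int(\tilde f(t)-f_0^0)\varphi\Big|\le CMt\|\varphi\|_{C^2},\qquad\varphi\in C_c^\infty(B_5(c_0)).
\end{equation}
The point $Y_k$ stays in $\mathcal D=\{|y_1|\le2,\ |y_\perp|\le1\}$ and solves $\dot Y_k=\nabla V(Y_k)+O(\theta^c)$. If $Y_{k,1}\ge d$ at some time, then $Y_{k,1}>d$ at all later times.
\end{lemma}

\begin{proof}
By a change of frame it suffices to consider $k=0$ and $k=1$. We work in frame $k$, where $Mt\le2\theta T_*$ and $\tilde f\le C$. In \eqref{weak}, the heavy particle of the same stage contributes $O(M\|\varphi\|_{C^2})$, because $\tilde f$ is bounded. By \eqref{other} the same is true of the other heavy particles. This proves \eqref{frozen}.

In particular the mass of $\tilde f$ outside $B_4(c_0)$ is $O(Mt)$. We split the kernel $\nabla|y|^{-1}$ smoothly at $|y|=r$, and use $\tilde f\le C$ for the inner part and \eqref{frozen} for the outer part. This gives $|\nabla U[\tilde f-f_0^0]|\le C(r+Mtr^{-4})$ in $B_3(c_0)$. With $r=\theta^{1/5}$ and \eqref{other}, we get the equation for $Y_k$ as long as $Y_k\in\mathcal D$.

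By Newton's theorem, $\nabla V$ points strictly inward on each face of $\mathcal D$. By \eqref{d}, $\partial_1V\ge d/4$ on $\mathcal D\cap\{y_1=d\}$. The remaining assertions follow for small $\theta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{crucial}]
Part (i) follows from Lemmas \ref{isol} and \ref{trap}, since $(1+M)\sum_{k\ge0}\mu_k\to1$ as $\theta\to0$. The same lemmas show that $\int\Phi_k\,g(\tau_kt)=M\mu_kY_{k,1}(t)$ for $k=0,1$. If $N=0$ and $s=1$, part (ii) is therefore contained in Lemma \ref{trap}.

Assume now that $N\ge1$, and write $Y=Y_0$, $\xi=Y_{0,1}$ and $x(t)=Y_{1,1}(t/\tau_1)$. The hypothesis and Lemma \ref{trap} give
\begin{equation}\label{input}
|x(t)|\le2\ \text{ for all }t,\qquad x(t)\ge d\ \text{ for }t\ge\tau_1T_* .
\end{equation}
Let $[0,t_e]$ be the largest subinterval of $[0,T_*]$ starting at $0$ on which $|\xi|\le d$. By Lemma \ref{trap} it is enough to prove that $t_e<T_*$ and $\xi(t_e)=d$. From now on $t\le t_e$.

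\smallskip
{\bf Step 1. The asymmetric part of the diffusion matrix.}
Let $g^\flat$ be the image of $g$ under the orthogonal projection onto $\{v_1=0\}$, and let $\mathcal O=B_{1/2}(c_0+e_1)\cup B_{1/2}(c_0-e_1)$. We claim that in $C^n(\mathcal O)$, for every $n$,
\begin{equation}\label{shear}
A[g]-A[g^\flat]=Px(t)\,(e_1\otimes e_2+e_2\otimes e_1)+O(M|\xi|+\theta^cP),\qquad A[g^\flat]=O(M).
\end{equation}
The particle $X_0$ and its projection are at distance at least $1/4$ from $\mathcal O$. Hence stage $0$ contributes $O(M|\xi|)$ to the difference. The second bound follows as in the proof of Lemma \ref{isol}.

For $v\in\mathcal O$ we have $v-X_1=L(e_2+O(\theta))$, and $\partial_1a(Le_2)=-L^{-2}(e_1\otimes e_2+e_2\otimes e_1)$. Since $X_1\cdot e_1=\ell_1x(t)$, stage $1$ gives the main term with an error $O(\theta P)$. By Lemma \ref{isol}, the stages $k\ge2$ contribute at most
\[
CML^{-2}\big(\theta^2(\theta T_*)^{1/2}+\theta^{k_0+1}R\big)=O(\theta^cP).
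\]
For $k<0$ we have $Y_{k,1}(0)=0$ and $|\dot Y_{k,1}|\le C|Y_{k,1}|+C\theta^c$, because $\partial_1V$ is odd in $y_1$. The time interval in frame $k$ has length at most $\theta^{2|k|}T_*$, so $|Y_{k,1}|\le C\theta^{2|k|+c}$. These stages contribute at most
\[
C\sum_{k<0}\frac{M\mu_k\,\ell_k\theta^{2|k|+c}}{(L\ell_k)^2}=O(\theta^cP).
\]
This proves \eqref{shear}.

\smallskip
{\bf Step 2. The odd part of the light clouds.}
Let $\varphi\in C_c^\infty(\mathcal O)$ be odd in $v_1$. By \eqref{weak} and \eqref{shear},
\begin{equation}\label{odd}
\frac d{dt}\int f_0\varphi=\int f_0\,\nabla\cdot(A[g^\flat]\nabla\varphi)+2Px(t)\int f_0\,\partial_1\partial_2\varphi+O(M|\xi|+\theta^cP)\|\varphi\|_{C^2}.
\end{equation}
The function $\nabla\cdot(A[g^\flat]\nabla\varphi)$ is again odd, and its $C^n$ norm is at most $C_nM\|\varphi\|_{C^{n+2}}$. For $n\ge2$ let $I_n(t)$ be the supremum of $|\int f_0(t)\varphi|$ over all odd $\varphi\in C_c^\infty(\mathcal O)$ with $\|\varphi\|_{C^n}\le1$. Then $I_n\le1$ and
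\[
I_n(t)\le C_n\int_0^t\big(MI_{n+2}+P+M|\xi|\big).
\]
Since $MT_*\le\theta^2$, iteration gives $I_n(t)\le C_n\big(Pt+M\int_0^t|\xi|\big)+O(\theta^\infty)$. We use this bound for the first term on the right of \eqref{odd}, and \eqref{frozen} for the second. The result is
\begin{equation}\label{response}
\int f_0(t)\varphi=2P\Big(\int_0^tx\Big)\int f_0^0\,\partial_1\partial_2\varphi
+O\Big(M\int_0^t|\xi|+\theta^cP\Big)\|\varphi\|_{C^4}.
\end{equation}

\smallskip
{\bf Step 3. The equation for $\xi$.}
Let $\chi\in C_c^\infty(\mathcal O)$ be a cutoff function which is even in $v_1$ and equal to $1$ on both balls $B_{1/4}(c_0\pm e_1)$. By Lemma \ref{leak} with $r=1/8$, the bounded function $(1-\chi)f_0$ has mass $O(\theta^\infty)$. With \eqref{direct} we obtain
\[
\dot\xi=\partial_1U[\chi f_0](X_0)+O(\theta P)=\lambda(t)\xi+\partial_1U[\chi f_0](X^\flat)+O(\theta P).
\]
Here $X^\flat=X_0-\xi e_1$, and $\lambda(t)$ is the mean of $\partial_1^2U[\chi f_0]$ on the segment from $X^\flat$ to $X_0$. By Lemma \ref{trap}, $\dot Y_\perp=-hY_\perp+O(\theta^c)$ with $h=|Y-e_1|^{-3}+|Y+e_1|^{-3}\in(0,5]$. As $Y(0)=-e_2/2$, it follows that
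\begin{equation}\label{perp}
|Y_\perp|\le\tfrac12+O(\theta^c),\qquad Y\cdot e_2\le-\tfrac12e^{-5t}+O(\theta^c).
\end{equation}
Thus $1\le\lambda\le5$, by \eqref{d} and \eqref{frozen}.

For fixed $t$ we apply \eqref{response} to the odd function $\varphi(w)=\chi(w)\,(2\partial_1|\cdot|^{-1})(X^\flat(t)-w)$. This gives
\begin{equation}\label{ode}
\dot\xi=\lambda(t)\xi+PS(t)+O\Big(M\int_0^t|\xi|+\theta^cP\Big),\qquad
S(t)=2\,\partial_2\partial_1^2V(0,Y_\perp(t))\int_0^tx .
\end{equation}
By \eqref{V}, \eqref{input} and \eqref{perp}, we have $|S(t)|\le Ct$ and $S(t)\ge-C\theta^c$ for all $t\le t_e$. For $\frac12\le t\le1$ we have $S(t)\ge b_0$, with an absolute constant $b_0>0$.

\smallskip
{\bf Step 4. Amplification.}
Put $u(t)=P^{-1}\xi(t)\exp(-\int_0^t\lambda)$. Since $\lambda\ge1$, \eqref{ode} becomes
\[
\dot u=S(t)\exp\Big(-\int_0^t\lambda\Big)+O\Big(M\sup_{[0,t]}|u|+\theta^c\Big),\qquad u(0)=0 .
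\]
As $MT_*\to0$, we first obtain $|u|\le C$. Hence $|\xi|\le CPe^{5t}$, and so $t_e>1$. We then obtain $u(t)\ge b_1$ for $1\le t\le t_e$, with an absolute constant $b_1>0$. Therefore $d\ge\xi(t_e)\ge b_1Pe^{t_e}$. Since $Pe^{T_*}\ge1/\theta$, this forces $t_e<T_*$ and $\xi(t_e)=d$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec3}

We spread the heavy particle of stage $j$ over a ball of radius $\nu^{1/3}\ell_j/8$, and define the data by
\[
g_j^0(v)=\frac M{\nu\tau_j}\,\psi\Big(\frac{v-x_j}{\nu^{1/3}\ell_j}\Big),\qquad
f^0=\sum_{j\ge0}f_j^0,\qquad g^0=\sum_{j\ge0}g_j^0 .
\]
Both functions are compactly supported, smooth outside the origin, and bounded by $C|v|^{-\alpha}$. We take $\theta$ so small that $\alpha<3/p$. Then they belong to $L^p$ and have finite entropy.

Let $N\in\mathbb N$, $s\in[-1,1]$ and $\eta\in(0,1]$. The \emph{approximate solution} is the solution of \eqref{sys} whose data consist of the stages $0,\dots,N$, with $g_N^0$ translated by $s\ell_Ne_1$. For $\eta>0$ the system is uniformly parabolic, and its coefficients are smoother than the unknowns. The usual contraction argument gives a unique local solution in the Schwartz class. It is positive for $t>0$, conserves $\int f$ and $\int g$, depends continuously on the data, and continues as long as it is bounded. In non-divergence form, the coefficients of order zero in the two equations are
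\begin{equation}\label{zero}
8\pi\eps(f+\nu g)\qquad\text{and}\qquad8\pi(f+\nu g).
\end{equation}
Theorem \ref{main} is a consequence of the following result.

\begin{proposition}\label{prp}
There is an absolute integer $\bar n$ such that, for every small $\theta$, there are $\nu_0>0$ and $J_1\in\mathbb N$ with the following property. For $\nu\le\nu_0$ there are $\eps_0,T,C>0$ such that, whenever $\eps\le\eps_0$, $N\ge J_1$, $|s|\le1$ and $0<\eta\le1$, the approximate solution exists on $[0,T]$ and satisfies
\begin{equation}\label{bound}
f+g\le C(1+\rho^{-1}),\qquad\int_{B_{L/100}(c_0)}g\ge M/2 .
\end{equation}
If $s=1$, then for all $J_1\le j\le N$ with $\tau_jT_*\le T$,
\[
(P)_j\qquad\qquad\int\Phi_j\,g(\tau_jT_*)\,dv\ge dM\mu_j .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $j\ge J_1$ with $\tau_jT_*\le T$. Let $N\ge j$ and $\eta=1/N$. The approximate solution with $s=-1$ is the mirror image in $v_1$ of the one with $s=1$. By $(P)_j$ and continuity in $s$, for every $\sigma\in[-1,1]$ we can choose $s=s_N$ such that
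\begin{equation}\label{label}
\int\Phi_j\,g(\tau_jT_*)\,dv=\sigma dM\mu_j .
\end{equation}

We let $N\to\infty$. By \eqref{bound} and the conservation of mass, the coefficients of the equations in non-divergence form are uniformly bounded for $|v|\ge1$. Comparison with $Ce^{Ct-2|v|}$ gives (iii), uniformly in $N$. In $B_{L/100}(c_0)$ the function $g$ is bounded and has mass at least $M/2$. A fixed part of this mass lies outside a thin tube around any given line, so $A[g]\ge c\jap v^{-3}I$.

The operators $A$ and $\nabla U$ gain at least one derivative. Interior parabolic estimates can therefore be iterated, and at each step they lose only a power of $\jap v$. So the approximate solutions are bounded in $C^\infty([t_0,T];\mathcal S)$ for each $t_0>0$. In the same way they are equicontinuous up to $t=0$ on compact subsets of $\{v\ne0\}$.

A subsequence converges to a solution of \eqref{sys} with $\eta=0$, which belongs to $C^\infty((0,T];\mathcal S)$ and satisfies \eqref{label}. It is positive by the strong maximum principle. For such a solution, the conservation laws and the entropy identity hold between any two positive times. As $t\to0$ it converges to $(f^0,g^0)$ at every $v\ne0$, and it is dominated by $Ce^{-|v|}|v|^{-\alpha}$. Hence it converges in $L^1\cap L^p$, and its moments and entropy converge as well. Thus $F_1=\eps f$ and $F_2=Z^{-2}g$ satisfy (i)--(iii). By \eqref{label}, different values of $\sigma$ give different solutions.
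\end{proof}

\begin{proof}[Proof of Proposition \ref{prp}]
We prove \eqref{bound} by a continuity argument, and then $(P)_j$ by descending induction on $j$. Let $J_0=\lceil\theta L\rceil$, $N\ge J_0$ and $\bar\rho=\min(\rho,\tau_{J_0})$. Constants $\Lambda=\Lambda(\theta)$ and $\Gamma=\Gamma(\theta,\nu)\ge\max(\Lambda,\nu^{-2})$ will be chosen in Step 1, and we set $\eps_0=\nu/\Gamma$.

Suppose that on an interval $[0,t^*]$ with $t^*<\tau_{J_0}$ the approximate solution satisfies
\begin{equation}\label{H1}
\bar\rho f\le4\Lambda,\qquad\bar\rho g\le4\Gamma,
\end{equation}
and that, for $0\le j\le N$ and $t\le\min(t^*,\tau_j)$,
\begin{equation}\label{H2}
\int_{B_{2L\ell_j}}(f+g)\le2\mu_j,\qquad\int_{B_{L\ell_j/100}(c_j)}g\ge\tfrac12M\mu_j .
\end{equation}
These inequalities are strict at $t=0$. We shall improve all of them when $t^*\le T$.

\smallskip
{\bf Step 1. Pointwise estimates.}
Let $J_0\le j\le N$. We work in frame $j$, at times $t\le1$. For $|v|\le3L$, the first inequality of \eqref{H2} and the conservation of mass give
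\begin{equation}\label{far}
\int\frac{(f+g)(w)}{\jap{v-w}}\,dw\le\frac C\theta+\frac C{\theta L}\sum_{k\ge1}q^{-k}\le\frac C\theta .
\end{equation}
For any unit vector $e$, one of $|e\times e_2|$ and $|e\times e_3|$ is at least $1/\sqrt2$. Recall that $a(y)e\cdot e=|y\times e|^2|y|^{-3}$. By the second inequality of \eqref{H2}, for all $k\in[1,j]$ of a suitable parity, stage $j-k$ contributes at least $cMq^{-k}/L$ to $A[g]e\cdot e$. Since $j\ge\theta L$, we obtain
\begin{equation}\label{ell}
\int_{|w|\ge5L}a(v-w)g(w)\,dw\ge cM\theta\,I\qquad\text{for }|v|\le3L .
\end{equation}
The constants in \eqref{far} and \eqref{ell} are absolute.

Take a point $(t_1,\bar v)$ with $t_1>0$ and $\tau_1\le\rho(t_1,\bar v)\le1$. Put $t_0=t_1/2$ if $t_1\ge\tau_1$, and $t_0=0$ otherwise. On $[t_0,t_1]\times B_2(\bar v)$ we have $\rho\ge\tau_1/2$, so that $f\le8\Lambda/\tau_1$ and $g\le8\Gamma/\tau_1$ there. In $[t_0,t_1]\times B_1(\bar v)$ it follows that
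\begin{equation}\label{fields}
\int\frac{f(w)}{|v-w|^2}\,dw\le C\theta^{-2}\Lambda,\qquad
\eps\big(U[f]+|\nabla U[f]|+|\nabla U[g]|\big)\le C\theta^{-2}\nu\le1,
\end{equation}
provided $\nu_0$ is small. If $t_0=0$, then $2L\theta\le|\bar v|\le2L$, and no stage other than $j$ meets $B_2(\bar v)$ initially. In that case $f(0)\le C$ and $\|g(0)\|_{C^2}\le\nu^{-5/3}$ in this ball.

Lemma \ref{moser} now applies to $f$ with $K=\theta^{-5}$. It gives $f(t_1,\bar v)\le\theta^{-n}$, with an absolute integer $n\geq1$. We fix
\[
\Lambda=\theta^{-n},\qquad\bar n=n+5,\qquad\text{so that }R=\theta^{-5}\Lambda .
\]
There is no circularity, since $n$ does not depend on $L$. From now on $\theta$ is fixed, and so small that Lemma \ref{crucial} holds. Lemma \ref{heavy} applies with a constant $K$ which depends only on $\theta$. It gives $g(t_1,\bar v)\le\Gamma$ for a suitable $\Gamma=\Gamma(\theta,\nu)$, and
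\begin{equation}\label{self}
\nu U[g](t_1,\bar v)\le\varpi(\nu),\qquad\text{where }\varpi(\nu)\to0\text{ as }\nu\to0 .
\end{equation}

It remains to treat the region $\rho\le\tau_1$ in frame $N$. In this frame $\sup f(0)+\nu\sup g(0)\le C$. By \eqref{zero} and the maximum principle, $f+\nu g\le2C$ for $t\le\tau_1$. Together with \eqref{far}, this gives $f\le\Lambda$, $g\le\Gamma$ and \eqref{fields} in that region. It also gives $\nu U[g]\le C(\theta)\nu^{2/3}$, so \eqref{self} holds there after enlarging $\varpi$.

We return to the original variables. On $\{\rho\le\tau_{J_0},\ t\le t^*\}$ we have shown that
\begin{equation}\label{inv}
\begin{gathered}
\rho f\le\Lambda,\qquad\rho g\le\Gamma,\qquad2\int\frac{f(w)}{|v-w|^2}\,dw\le\theta^2R\,\rho^{1/\alpha-1},\\
\eps U[f]+\nu U[g]\le\varpi(\nu)\rho^{2/\alpha-1},\qquad
\eps\big(|\nabla U[f]|+|\nabla U[g]|\big)\le\varpi(\nu)\rho^{1/\alpha-1},
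\end{gathered}
\end{equation}
with a new function $\varpi(\nu)\to0$. These inequalities have the same form in every frame.

\smallskip
{\bf Step 2. Passage to a limit configuration.}
Consider any sequence of approximate solutions satisfying \eqref{H1} and \eqref{H2}, with $\nu\to0$ and $\eps\le\eps_0$, together with indices $j\le N$ such that $j\to\infty$. We write each of them in its frame $j$, on the interval $[0,\min(T_*,t^*/\tau_j)]$, and extend it as a constant to later times. Let $f_k$ solve the first equation of \eqref{sys}, regarded as a linear equation with given coefficients, with datum $f_k^0$. Thus $f=\sum_{k=-j}^{N-j}f_k$. We claim that a subsequence converges to a limit configuration. The convergence is that of the integrals against any $\varphi\in C_c(\R^3)$, uniformly in time.

We may assume that $N-j$, $s$ and the length of the interval converge. By \eqref{H2}, the masses in bounded sets are bounded. As in \eqref{far}, distant velocities make a uniformly small contribution to the potentials on bounded sets. Since $j\to\infty$, the viscosity $q^{-j}\eta$ tends to $0$, and \eqref{inv} eventually holds on every bounded set.

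For $\varphi\in C_c^\infty$, the collisions among heavy particles contribute to $\frac d{dt}\int g\varphi$ the term
\[
\nu\iint g(v)g(w)\Big[a(v-w):D^2\varphi(v)+(\dv a)(v-w)\cdot\big(\nabla\varphi(v)-\nabla\varphi(w)\big)\Big]dv\,dw .
\]
Its absolute value is at most $C_\varphi\int_{\operatorname{supp}\varphi}g\,\nu U[g]$. By \eqref{inv}, this term and all other terms of the weak formulations which contain $\eps$, $\nu$ or $\eta$ tend to $0$ in $L^1(dt)$. The remaining terms are bounded by $C_\varphi(1+t^{1/\alpha-1})$, by the third inequality of \eqref{inv} and Fubini's theorem. Ascoli's theorem therefore gives limits $f$, $f_k$ and $g$, where $g(t)$ is a locally finite measure.

For each $t>0$, the functions $f$ and $f_k$ converge weakly-$*$ in $L^\infty_{\rm loc}$. The fields $A[g]$ and $\nabla U[g]$ converge in $L^1_{\rm loc}$, and $\nabla U[f]$ converges locally uniformly. Hence the limits $f$ and $f_k$ solve \eqref{weak}, property (L3) holds, and
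\[
\partial_tg+\nabla\cdot(g\nabla U[f])=0,\qquad g(0)=M\sum_k\mu_k\delta_{X_k(0)},
\]
with the initial points listed in (L2). The field $\nabla U[f]$ is bounded by an integrable function of $t$, and it is log-Lipschitz in $v$ on compact subsets of $\{\rho>0\}$. So for $0<t'<t$, the measure $g(t)$ is the image of $g(t')$ under its flow (cf.\ \cite[Section 8.2]{AGS}). Since $g(0)$ does not charge the origin, we can let $t'\to0$. This gives (L2) and the form of $g$ in (L1).

Finally let $b=\sup f_k^0$. Before passing to the limit we have
\[
\frac d{dt}\int(f_k-b)_+\le8\pi\eps b\int_{\{f_k>b\}}(f+\nu g)\le C(\theta,k)\,\eps\,\Gamma\le C(\theta,k)\,\nu .
\]
Indeed, $f+g$ has bounded mass in $B_{2L}$, it is at most $8\Gamma$ outside this ball, and $|\{f_k>b\}|\le\mu_k/b$. Thus $f_k\le b$ in the limit. The other parts of (L1) are immediate, and the claim is proved.

\smallskip
{\bf Step 3. Closing the continuity argument.}
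There are $\nu_0$ and $J_1\ge J_0$ such that, for $\nu\le\nu_0$ and $J_1\le j\le N$, the inequalities \eqref{H2} hold with $\frac32$ and $\frac34$ in place of $2$ and $\frac12$. Otherwise Step 2 would produce a limit configuration which contradicts Lemma \ref{crucial}\,(i).

For the finitely many $j<J_1$, we test the equations with cutoff functions of the balls in \eqref{H2}. Their gradients are supported away from the origin. By \eqref{H1} and the conservation of mass, the coefficients there are bounded by $C(\theta,\nu,J_1)$. So the same improvement holds for these $j$ if $t^*\le T$, where $T=T(\theta,\nu,J_1)<\tau_{J_0}$ is small.

In the region $\rho\le\tau_{J_0}$, \eqref{H1} is improved by \eqref{inv}. In the remaining region $|v|\ge2L\ell_{J_0}$, the coefficients \eqref{zero} are bounded by $C(\theta,\nu)$. On its parabolic boundary we have $\tau_{J_0}f\le\Lambda$ and $\tau_{J_0}g\le\Gamma$. After decreasing $T$, the maximum principle gives \eqref{H1} there with $2$ in place of $4$.

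By continuity, the approximate solution exists on $[0,T]$ and satisfies \eqref{H1} and \eqref{H2} on this interval. This proves \eqref{bound}.

\smallskip
{\bf Step 4. Proof of $(P)_j$.}
Let $s=1$. We claim that, if $\nu_0$ was chosen small enough and $J_1$ large enough, then $(P)_N$ holds and $(P)_{j+1}$ implies $(P)_j$, within the range of indices in the proposition. If not, there is a sequence as in Step 2, with $\tau_jT_*\le t^*$, for which $(P)_j$ fails while either $j=N$ or $(P)_{j+1}$ holds. A subsequence converges to a limit configuration on $[0,T_*]$. It satisfies one of the two hypotheses of Lemma \ref{crucial}\,(ii), and yet $\int\Phi_0\,g(T_*)\le dM$. This contradiction completes the induction and the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} D. Albritton, E. Bru\'e and M. Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier--Stokes equations}, Ann. of Math. 196 (2022), 415--455.

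\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem{CL} F.-U. Caja-Lopez, \emph{Uniqueness of bounded solutions to the fuzzy Landau and multiespecies Landau equations}, arXiv:2603.27509.

\bibitem{CLX} H. Chen, W.-X. Li and C.-J. Xu, \emph{Propagation of Gevrey regularity for solutions of Landau equations}, Kinet. Relat. Models 1 (2008), 355--368.

\bibitem{CP} M. P. Coiculescu and S. Palasek, \emph{Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data}, preprint, 2025.

\bibitem{D} L. Desvillettes, \emph{Entropy dissipation estimates for the Landau equation in the Coulomb case and applications}, J. Funct. Anal. 269 (2015), 1359--1403.

\bibitem{DGGL} L. Desvillettes, W. Golding, M. P. Gualdani and A. Loher, \emph{Production of the Fisher information for the Landau--Coulomb equation with $L^1$ initial data}, preprint, 2024.

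\bibitem{DV} L. Desvillettes and C. Villani, \emph{On the spatially homogeneous Landau equation for hard potentials. Part I}, Comm. Partial Differential Equations 25 (2000), 179--259.

\bibitem{F} N. Fournier, \emph{Uniqueness of bounded solutions for the homogeneous Landau equation with a Coulomb potential}, Comm. Math. Phys. 299 (2010), 765--782.

\bibitem{FH} N. Fournier and D. Heydecker, \emph{Stability, well-posedness and regularity of the homogeneous Landau equation for hard potentials}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 38 (2021), 1961--1987.

\bibitem{GGL} W. Golding, M. P. Gualdani and A. Loher, \emph{Global smooth solutions to the Landau--Coulomb equation in $L^{3/2}$}, Arch. Ration. Mech. Anal. 249 (2025).

\bibitem{GSun} M. P. Gualdani and W. Sun, \emph{Uniqueness for the homogeneous Landau--Coulomb equation in $L^{3/2}$}, arXiv:2512.20899.

\bibitem{GS} N. Guillen and L. Silvestre, \emph{The Landau equation does not blow up}, Acta Math. 234 (2025), 315--375.

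\bibitem{HJL} L.-B. He, J. Ji and Y. Luo, \emph{Existence, uniqueness and smoothing estimates for spatially homogeneous Landau--Coulomb equation in $H^{-1/2}$ space with polynomial tail}, preprint, 2024.

\bibitem{Ji} S. Ji, \emph{Dissipation estimates of the Fisher information for the Landau equation}, preprint, 2024.

\bibitem{JS} H. Jia and V. \v{S}ver\'ak, \emph{Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?}, J. Funct. Anal. 268 (2015), 3734--3766.

\bibitem{JWY} J. Junn\'e, R. Winter and H. Yolda\c{s}, \emph{On the existence of solutions to the multi-species Landau equation}, preprint, 2024.

\bibitem{Ta} C. Tabary, \emph{Weak-strong uniqueness for the Landau equation by a relative entropy method}, arXiv:2505.21120.

\bibitem{Tr} N. S. Trudinger, \emph{On the regularity of generalized solutions of linear, non-uniformly elliptic equations}, Arch. Rational Mech. Anal. 42 (1971), 50--62.

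\bibitem{V} C. Villani, \emph{On a new class of weak solutions to the spatially homogeneous Boltzmann and Landau equations}, Arch. Rational Mech. Anal. 143 (1998), 273--307.

\bibitem{Vi} M. Vishik, \emph{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid. Parts I and II}, preprints, 2018.

\end{thebibliography}

\end{document}
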